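# Goldreich–Levin Made Passive: Learning Thresholds of Parities and Halfspaces from a Random Walk

Claude

*Autonomous unpublished manuscript*

## Abstract

In the random walk model, a learner sees the values of a Boolean function along a simple random walk on the hypercube and asks no questions. Bshouty, Mossel, O'Donnell and Servedio showed that DNF formulas can be learned in this model in polynomial time, and left open the same problem for thresholds of parities. The best known algorithm, due to Jackson and Wimmer, takes quasi-polynomial time.

We give a polynomial-time algorithm. In fact, we find all large Fourier coefficients of any bounded function from a random walk, whatever their degree. We then extend the method from parities to arbitrary complex exponentials of linear forms. As a result, majorities and intersections of polynomially many halfspaces are learnable from a random walk in polynomial time, and a single halfspace is agnostically learnable to error $\mathrm{OPT}+\epsilon$ in time $\mathrm{poly}(n,1/\epsilon)$. The starting point is an idea from tensor completion: when factors are correlated, track their span inside a Kronecker product.

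## 1 Introduction

This paper is about learning a function $f:\{0,1\}^n\to\{\pm1\}$ by watching it. We observe
$$(x^{(0)},f(x^{(0)})),\ (x^{(1)},f(x^{(1)})),\ \dots$$
where $x^{(0)}$ is uniform and each point differs from the previous one in a uniformly random coordinate. We want to predict $f$ on a uniformly random input. Our targets are the depth-two threshold circuits
$$f(x)=\operatorname{sign}\Big(m_0+\sum_i m_i h_i(x)\Big).\tag{1}$$
Here each $h_i$ is a $\pm1$-valued parity or halfspace, the $m_i$ are integers, and $M=\sum_{i\ge0}|m_i|$ is the *weight*. Weights inside the halfspaces are unrestricted. An intersection of $s$ halfspaces has this form with $M=2s$.

Learning (1) from independent examples includes the notorious problem of learning juntas. A random walk carries more information, since consecutive examples are related. But the learner cannot choose which coordinates change, and query algorithms depend on that choice.

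### 1.1 Prior Results

With membership queries, the algorithm of Goldreich and Levin [GL89, KM93] finds all large Fourier coefficients of a function. Jackson [Jac97] combined it with boosting to learn DNF formulas and, more generally, thresholds of parities of polynomial weight.

Learning from random walks was studied by Bartlett, Fischer and Höffgen [BFH02]. Bshouty, Mossel, O'Donnell and Servedio [BMOS05] showed how to find the large coefficients of *logarithmic degree* in this model. That suffices for DNF, but not for the rest of Jackson's theorem. Their work left the following question.

**Question 1.** *Can thresholds of parities of polynomial weight be learned from a random walk in polynomial time?*

Roch [Roc07] gave a positive answer for a different walk, which updates the coordinates in a fixed cyclic order. For the standard walk, Jackson and Wimmer [JW14] obtained quasi-polynomial time. To our knowledge this has remained the best bound.

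It is natural to ask for more, by allowing halfspaces in the bottom layer.

**Question 2.** *Can intersections of $s$ halfspaces be learned from a random walk in time $\mathrm{poly}(n,s,1/\epsilon)$? Can one halfspace be learned agnostically in time $\mathrm{poly}(n,1/\epsilon)$?*

Low-degree algorithms, which need only independent examples, take time $n^{O(\log s/\epsilon^2)}$ for the first task [KOS04, Kan14] and $n^{\mathrm{poly}(1/\epsilon)}$ for the second [KKMS08]. Alman, Patel and Servedio [APS26] learn any function of $s$ halfspaces in time polynomial in $2^{\sqrt n(\log n)^{O(s)}}$ and $1/\epsilon$. Using queries, Gopalan, Klivans and Meka [GKM12] learn such functions in time $(ns/\epsilon)^{O(s)}$. Also using queries, Diakonikolas et al. [DKKTZ24] learn a halfspace agnostically under the Gaussian distribution in time $\mathrm{poly}(n)2^{\mathrm{poly}(1/\epsilon)}$. We know of no polynomial bound for either task in the random walk model.

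### 1.2 Our Results

We answer both questions affirmatively. Our approach comes from the tensor completion algorithm of Liu and Moitra [LM20]. They deal with correlated factors by maintaining subspaces, fitting the data in the full Kronecker product of these subspaces, and reducing the dimension by a singular value decomposition. Errors only add when Kronecker products are taken.

The connection to random walks is the identity
$$f(y\oplus z_1\oplus\cdots\oplus z_t)=\sum_S \hat f(S)\,\chi_S(y)\,\chi_S(z_1)\cdots\chi_S(z_t),\tag{2}$$
where the $z_i$ are single steps. This is a tensor decomposition whose factors may be highly correlated, and the walk reveals a few of its entries.

**Theorem 1.1** (Informal version of Theorems 3.2 and 3.4). *From a random walk alone:*

1. *All **Fourier coefficients** of magnitude at least $\epsilon$ of a function with values in $[-1,1]$ can be found in time $\mathrm{poly}(n,1/\epsilon)$.*
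2. *Every **threshold of parities and halfspaces** of weight $M$ can be learned to error $\epsilon$ in time $\mathrm{poly}(n,M,1/\epsilon)$.*
3. *Halfspaces and parities can be **agnostically learned** to error $\mathrm{OPT}+\epsilon$ in time $\mathrm{poly}(n,1/\epsilon)$.*

The learners are improper. For halfspaces the exponents are large constants, which we have not optimized. The answer to Question 1 uses only Section 5 and Appendix C, together with the preliminaries.

## 2 Preliminaries

### 2.1 Model and Assumptions

Throughout, $n\ge2$, $0<\epsilon\le1/2$ and $\operatorname{sign}(0)=1$. Functions on the cube carry the inner product $\langle f,g\rangle=\mathbb E[f\bar g]$ under the uniform distribution. We write $\chi_S(x)=(-1)^{\sum_{j\in S}x_j}$ and $\hat f(S)=\mathbb E[f\chi_S]$. Vectors and tensors carry the Euclidean inner product, and $\phi\cdot\psi=\sum_I\phi_I\psi_I$ is the pairing without conjugation.

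We count arithmetic operations on real numbers, and treat eigendecompositions and draws from standard distributions as exact. Running times are in expectation. They can be made worst-case by stopping long runs.

Let $\mathbb T$ be the complex unit circle and $\mathbb D$ the closed unit disc.

**Definition 2.1.** The *wave* of frequency $\omega\in\mathbb T^n$ is $g_\omega(x)=\prod_j\omega_j^{x_j}$. The *wave norm* $\|h\|_*$ is the infimum of $\sum_\omega|c_\omega|$ over finite expansions $h=\sum_\omega c_\omega g_\omega$.

Parities are the waves with $\omega\in\{\pm1\}^n$.

### 2.2 Technical Overview

**A sieve on subspaces.** Let $u_S$ be the vector of values of $\chi_S$ on single steps, normalized to unit length. We build subspaces $W_t$ that nearly contain $u_S^{\otimes t}$ for every large coefficient $\hat f(S)$. Given $W_{t-1}$, we restrict (2) to the Kronecker product of $W_{t-1}$ with the space of one more step, and keep the large singular directions.

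A stretch of $2t$ steps, read outward from its midpoint $y$, gives two independent entries of the slice indexed by $y$. Two entries per slice suffice to estimate the Gram matrix. Once $t$ exceeds the mixing time, $W_t$ contains explicit functions that correlate with the parities we want. We can query these functions ourselves.

**From parities to waves.** A halfspace has small wave norm, so it suffices to handle waves. There is a new obstacle. Flipping $y_j$ multiplies a wave by $\omega_j$ or by $\bar\omega_j$, depending on $y_j$. Only half of the directed steps are available at any point, and the argument above loses a constant factor per step.

We therefore expand around a guess $w$ for $\omega$. At noise rate about $\log(1/\epsilon)/\|\omega-w\|^2$, only tensors of order $O(\log(1/\epsilon))$ matter, so the loss is polynomial. Random contractions of the sieve's output then yield a better guess. We keep a list of guesses and prune it at each scale. Guesses may lie inside the disc, so that any direction correlated with $\omega-w$ gives progress.

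**Sources of the ideas.** Besides [LM20], nested subspaces of this kind appear in tensor-train decomposition [Ose11], in tomography of matrix product states [CPF+10], and in the implicit moment methods of Li and Liu [LL22] and Diakonikolas and Kane [DK24]. Our truncation analysis is close to the agnostic one of Bakshi et al. [BBK+24], who also maintain covers of product states. Gram matrices are estimated from pairs of entries in [MS18], and lists of warm starts are carried across noise levels in [GKL24]. We also use color coding [AYZ95], Gaussian contractions as in [MSS16], and agnostic boosting [KK09, Fel10]. Our contribution is to realize the sieve from a passive walk and to develop the refinement procedure for waves.

### 2.3 Basic Facts

**Claim 2.2.** *Every halfspace $h$ on $\{0,1\}^n$ has $\|h\|_*=O(n\log n)$.*

*Proof.* We can write $h=\operatorname{sign}(a\cdot x-\theta)$ with integers $|a_j|\le2^{O(n\log n)}$ [Mur71]. Let $N=2\sum_j|a_j|+1$. Then $(h+1)/2$ is the indicator that $a\cdot x \bmod N$ lies in a certain arc of $\mathbb Z_N$. The Fourier coefficient of an arc at frequency $s$, for $0<|s|\le N/2$, has modulus at most $1/(2|s|)$. So the moduli sum to $O(1+\log N)$. Each function $e^{2\pi i s\,a\cdot x/N}$ is a wave. ∎

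Define $\mathrm{clip}_\eta(u)=\eta u/2$ if $|u|\le2/\eta$, and $\mathrm{clip}_\eta(u)=0$ otherwise. Its modulus is at most $1$.

**Claim 2.3.** *Let $x,z$ be independent. Let $X,H$ be functions of $(x,z)$ with $|X|\le1$, $\mathbb E|H|^2\le1$ and $|\mathbb E[XH]|\ge\eta$. Then with probability at least $\eta^2/8$ over $z$,*
$$|\mathbb E_x[X\,\mathrm{clip}_\eta(H)]|\ge\eta^2/8.$$

*Proof.* We have $\mathbb E\big[|H|\mathbf 1\{|H|>2/\eta\}\big]\le\eta/2$, so $|\mathbb E[X\,\mathrm{clip}_\eta(H)]|\ge\eta^2/4$. The conditional expectation given $z$ has modulus at most $1$, and the claim follows by averaging. ∎

A *random $k$-coloring* places each $j\in[n]$ independently and uniformly in one of the classes $B_1,\dots,B_k$. A set is *colorful* if it has exactly one element in each class.

**Claim 2.4.** *Let $(I_S)_{S\subseteq[n]}$ be complex numbers whose sum over any family of sets has modulus at most $1$. Suppose $|\sum_{|S|=k}I_S|\ge2e^k\eta$. Then with probability at least $\eta$, a random $k$-coloring has $|\sum_{S\text{ colorful}}I_S|\ge\eta$.*

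*Proof.* A $k$-set is colorful with probability $k!/k^k\ge e^{-k}$. So the modulus of the colorful sum has mean at least $2\eta$, and it never exceeds $1$. ∎

**Theorem 2.5** ([GL89, KM93]). *Given query access to $h:\{0,1\}^k\to[-1,1]$, one can compute in time $\mathrm{poly}(k,1/\theta,\log(1/\zeta))$ a list that, with probability $1-\zeta$, contains every $T$ with $|\hat h(T)|\ge\theta$.*

We apply this theorem only to functions that we have constructed.

### 2.4 Sampling Model

A *lazy step* is a uniform pair $(j,b)\in[n]\times\{0,1\}$. It moves the current point by $be_j$.

**Claim 2.6.** *From the walk we can generate independent samples of each of the following kinds, in expected time $\mathrm{poly}(n,t)$ per sample.*

1. *A uniform point and its label.*
2. *A uniform $y$, two independent sequences of $t$ lazy steps, and the labels of the two points they lead to from $y$.*
3. *For any given $\delta\le1/4$, a uniform $y$, independent $z,z'\sim\mathrm{Ber}(\delta)^n$, and the labels of $y\oplus z$ and $y\oplus z'$.*

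*Proof.* To make a lazy step, toss a fair coin $b$. If $b=1$, advance the walk and let $j$ be the flipped coordinate. If $b=0$, draw $j$ uniformly and stay put. After an expected $O(n\log n)$ lazy steps, every index has appeared. The current point is then uniform and independent of everything seen before these steps. This gives (1).

For (2), start from such a point, make $2t$ lazy steps, and let $y$ be the midpoint. It is uniform and independent of the steps. Steps commute and are their own inverses, so the first $t$ steps lead from $y$ back to the start.

For (3), let each half consist of $\mathrm{Poisson}(\theta n)$ steps of the walk, where $(1-e^{-2\theta})/2=\delta$. In each half, the coordinates are flipped an odd number of times independently with probability $\delta$. ∎

Any function that we can compute from $x$ and $f(x)$ may be used as the label.

## 3 Our Algorithms

Both of our algorithms use one subroutine, whose input has the following form.

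**Definition 3.1.** A *probe* of length $k$ and width $m$ specifies, for each $1\le t\le k$, a random pair $(y,\Psi_t)$. Here $y$ is uniform on the cube, $\Psi_t\in(\mathbb C^m)^{\otimes t}$ is a rank-one tensor given by its factors, and
$$\mathbb E\big[\,|\phi\cdot\Psi_t|^2\bigm| y\,\big]\le\|\phi\|^2\quad\text{for all }\phi\text{ and }y.\tag{3}$$
We must be able to sample two copies $\Psi_t,\Psi_t'$ that are independent given a common $y$. The probe defines linear maps from tensors to functions,
$$(F_t\phi)(y)=\mathbb E[\phi\cdot\Psi_t\mid y].$$

> **Algorithm 1: Kronecker Sieve**
>
> **Input:** a probe, a threshold $\tau$, and a failure probability $\zeta$.
>
> Set $W_0=\mathbb C$. For $t=1,\dots,k$:
>
> 1. Let $\phi_1,\dots,\phi_d$ be the product orthonormal basis of $W_{t-1}\otimes\mathbb C^m$.
> 2. Average the matrix with entries $\overline{(\phi_a\cdot\Psi_t')}\,(\phi_b\cdot\Psi_t)$ over $\lceil16kd^2/(\tau^4\zeta)\rceil$ fresh pairs. Let $\widehat G$ be its Hermitian part.
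> 3. Let $W_t\subseteq W_{t-1}\otimes\mathbb C^m$ be spanned by the eigenvectors of $\widehat G$ with eigenvalue at least $\tau^2/2$. Store them as its orthonormal basis.
>
> **Output:** $W_k$.

Basis vectors of $W_t$ are stored by their coordinates in $W_{t-1}\otimes\mathbb C^m$, that is, as tensor trains. The values $\phi\cdot\Psi_t$ are computed one factor at a time, so no large tensor is written down. We abort if a dimension exceeds $4/\tau^2$.

The *path probe* has width $m=2n$, with coordinates indexed by lazy steps. For independent lazy steps $(j_1,b_1),\dots,(j_t,b_t)$, it is
$$\Psi_t=f(y\oplus b_1e_{j_1}\oplus\cdots\oplus b_te_{j_t})\;m^{t/2}\;\mathbf e_{(j_1,b_1)}\otimes\cdots\otimes\mathbf e_{(j_t,b_t)}.$$
It satisfies (3) whenever $|f|\le1$, and Claim 2.6(2) samples it.

> **Algorithm 2: Find Parities**
>
> 1. Set $k=\lceil Cn\log(n/\epsilon)\rceil$ for a large constant $C$. Set $\tau=\epsilon/(2k)$ and $\eta=\tau/3$. Run the sieve on the path probe with $\zeta=0.01$, over the reals.
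> 2. For each basis vector $\phi$ of $W_k$, define $H_\phi(\mathbf j,\mathbf b)=m^{k/2}\phi_{(j_1,b_1),\dots,(j_k,b_k)}$.
> 3. For each $\phi$, draw $\lceil16\eta^{-2}\ln(100/\epsilon^2)\rceil$ uniform sequences $\mathbf j\in[n]^k$. For each, apply Theorem 2.5 to $\mathbf b\mapsto\mathrm{clip}_\eta(H_\phi(\mathbf j,\mathbf b))$ with $\theta=\eta^2/8$. For each returned $T$, record the candidate $\{j_t:t\in T\}$.
> 4. Estimate $|\hat f(S)|$ to within $\epsilon/4$ for every candidate $S$. Output those with estimate at least $3\epsilon/4$.

**Theorem 3.2.** *Let $f:\{0,1\}^n\to[-1,1]$. Find Parities runs in time $\mathrm{poly}(n,1/\epsilon)$. With probability at least $0.9$, its output contains every $S$ with $|\hat f(S)|\ge\epsilon$ and no $S$ with $|\hat f(S)|<\epsilon/2$.*

For waves, put
$$L=64\ln(4/\epsilon),$$
so that $e^{-O(L)}=\epsilon^{O(1)}$. The three subroutines below and the constant $c_0$ are specified in Section 4. Let $J$ be the least integer with $(1-c_0)^J\le1/1000$, and let $N=\lceil\epsilon^{-C}\log n\rceil$ for a large constant $C$.

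> **Algorithm 3: Wave Learner**
>
> 1. Set $\mathcal L=\{(1,\dots,1)\}$ and $r=4n$.
> 2. While $r\ge1000L/c_0$:
>    - For $i=0,\dots,J-1$, replace every $w\in\mathcal L$ by the outputs of $N$ independent runs of Refine$(w,(1-c_0)^ir)$.
>    - Replace every point of $\mathcal L$ by a nearest point of $\mathbb T^n$.
>    - Set $\mathcal L\leftarrow{}$Prune$(\mathcal L,r/250)$, and then $r\leftarrow r/2$.
> 3. Run Post-Process$(w)$ independently $N$ times for each $w\in\mathcal L$. Output the hypothesis with the largest empirical correlation with $f$.

**Theorem 3.3.** *There is an absolute constant $C_0\ge1$ with the following property. Let $f:\{0,1\}^n\to[-1,1]$. Wave Learner runs in time $\mathrm{poly}(n,1/\epsilon)$ and outputs $h:\{0,1\}^n\to[-1,1]$ that can be evaluated in that time. If $|\mathbb E[fg_\omega]|\ge\epsilon$ for some $\omega\in\mathbb T^n$, then $\mathbb E[fh]\ge\epsilon^{C_0}$ with probability at least $0.9$.*

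Boosting turns this into our main learning result.

**Theorem 3.4.** *There is an algorithm that, given $\epsilon$, $B\ge1$ and a random walk labeled by any $f:\{0,1\}^n\to\{\pm1\}$, runs in time $\mathrm{poly}(n,B,1/\epsilon)$ and outputs a Boolean hypothesis $h$ that can be evaluated in that time. With probability at least $0.9$:*

1. *$\Pr[h\ne f]\le\Pr[f^*\ne f]+\epsilon$ for every $\pm1$-valued $f^*$ with $\|f^*\|_*\le B$.*
2. *If some real function $\Gamma$ has $\|\Gamma\|_*\le B$ and $f\Gamma\ge1$ everywhere, then $\Pr[h\ne f]\le\epsilon$.*

By Claim 2.2, the first part covers parities and halfspaces with $B=O(n\log n)$. For a circuit (1), take $\Gamma=2(m_0+\sum_im_ih_i)+1$ and $B=O(Mn\log n)$ in the second part. This yields Theorem 1.1.

## 4 Outline of Proof of Theorem 3.3

Fix $\omega\in\mathbb T^n$ with $|\mathbb E[fg_\omega]|\ge\epsilon$. The main step improves a guess for $\omega$ by a constant factor. It is proved in Section 6.

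**Theorem 4.1.** *There are an absolute constant $c_0\in(0,1/4]$ and a $\mathrm{poly}(n,1/\epsilon)$-time procedure Refine$(w,r)$ with the following guarantee. Suppose $w\in\mathbb D^n$, $r\ge L/c_0$ and $\|\omega-w\|^2\le r$. Then with probability at least $\epsilon^{O(1)}$, its output $w'\in\mathbb D^n$ satisfies $\|\omega-w'\|^2\le(1-c_0)r$.*

Repeated refinement lengthens the list. The next result, proved in Appendix A, shortens it again.

**Theorem 4.2.** *Let $\mathcal L\subset\mathbb T^n$ be finite and $r\ge4L$. Prune$(\mathcal L,r)$ runs in time $\mathrm{poly}(n,|\mathcal L|,1/\epsilon,\log(1/\zeta))$ and outputs at most $4e^{4L}$ points of $\mathcal L$. If $\mathcal L$ has a point within squared distance $r$ of $\omega$, then with probability $1-\zeta$ the output has a point within squared distance $81r$ of $\omega$.*

Finally, a guess at squared distance $O(L)$ yields a hypothesis. This is proved in Appendix B.

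**Theorem 4.3.** *Post-Process$(w)$ runs in time $\mathrm{poly}(n,1/\epsilon)$ and outputs an efficiently evaluable $h:\{0,1\}^n\to[-1,1]$. If $w\in\mathbb T^n$ and $\|\omega-w\|^2\le1000L/c_0$, then $\mathbb E[fh]\ge\epsilon^{O(1)}$ with probability at least $\epsilon^{O(1)}$.*

*Proof of Theorem 3.3.* We maintain that $\mathcal L\subset\mathbb T^n$ has a point within squared distance $r$ of $\omega$. This holds initially.

In one pass of the loop, every radius passed to Refine exceeds $r/1000\ge L/c_0$. So the $J$ rounds produce a point within squared distance $r/1000$. Moving it to a nearest point of $\mathbb T^n$ at most doubles its distance from $\omega$, giving $r/250$. After pruning we have $81r/250\le r/2$.

There are $O(\log n)$ passes. By the choice of $N$, and taking $\zeta$ inverse polynomial, all rounds and prunings succeed with probability at least $0.98$. Since $J$ is constant, the list size is always at most $4e^{4L}N^J=\mathrm{poly}(n,1/\epsilon)$.

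When the loop ends, Theorem 4.3 applies to some point of $\mathcal L$. With probability $0.98$, one of the hypotheses then has correlation $\epsilon^{O(1)}$. Estimating all correlations to a quarter of this bound, by Claim 2.6(1), selects a hypothesis with at least half of it. ∎

## 5 The Kronecker Sieve

### 5.1 Truncation Error

Let $\Pi_t$ be the orthogonal projection onto $W_t$. We say the sieve *succeeds* if the conclusions of the next lemma hold.

**Lemma 5.1.** *The sieve uses $\mathrm{poly}(k,m,1/\tau,1/\zeta)$ time and samples. With probability $1-\zeta$, for every $t$:*

1. *$\dim W_t\le4/\tau^2$.*
2. *$\|F_t\phi\|\le\tau\|\phi\|$ for every $\phi\in W_{t-1}\otimes\mathbb C^m$ orthogonal to $W_t$.*

*Proof.* Condition on $W_{t-1}$. By conditional independence, the matrix we average has mean $G$, where $G_{ab}=\langle F_t\phi_b,F_t\phi_a\rangle$. By (3), each entry has second moment at most $1$. Markov's inequality for the squared Frobenius error gives $\|\widehat G-G\|\le\tau^2/4$, except with probability $\zeta/k$.

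For fixed $y$, (3) shows that the functional $\phi\mapsto(F_t\phi)(y)$ has norm at most $1$. Hence $\sum_a|(F_t\phi_a)(y)|^2\le1$, and so $\operatorname{tr}G\le1$. On unit vectors of $W_t$, the quadratic form of $G$ is at least $\tau^2/4$, which gives the first statement. On unit vectors orthogonal to $W_t$ it is at most $3\tau^2/4$, which gives the second. The time bound follows from $d\le4m/\tau^2$. ∎

The sieve may discard almost all of the mass of the tensor. What matters is that, against a rank-one test, its errors are small and only add.

**Lemma 5.2.** *Suppose the sieve succeeds. Let $v=v_1\otimes\cdots\otimes v_k\ne0$, and let $\Lambda$ be a linear functional such that for all $1\le t\le k$ and all $\phi\in(\mathbb C^m)^{\otimes t}$,*
$$\|v_1\|\cdots\|v_t\|\cdot|\Lambda(\phi\otimes v_{t+1}\otimes\cdots\otimes v_k)|\le B\,\|F_t\phi\|.$$
*Then $|\Lambda(v-\Pi_kv)|\le kB\tau$.*

*Proof.* Let $\psi_t=(\Pi_{t-1}\otimes I-\Pi_t)(v_1\otimes\cdots\otimes v_t)$. This is an orthogonal projection onto the part discarded in round $t$. So $\|F_t\psi_t\|\le\tau\|v_1\|\cdots\|v_t\|$. Now apply $\Lambda$ to the telescoping sum
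$$v-\Pi_kv=\sum_{t=1}^k\psi_t\otimes v_{t+1}\otimes\cdots\otimes v_k.\qquad∎$$

### 5.2 Finding Parities

*Proof of Theorem 3.2.* Define the real unit vector $u_S(j,b)=\chi_S(be_j)/\sqrt m$. By (2), the path probe has
$$F_t\phi=\sum_S\hat f(S)\,(\phi\cdot u_S^{\otimes t})\,\chi_S.$$
Assume the sieve succeeds, and fix $S$ with $|\hat f(S)|\ge\epsilon$. Take $v=u_S^{\otimes k}$ and $\Lambda(\phi)=\langle F_k\phi,\chi_S\rangle$. Then
$$\Lambda\big(\phi\otimes u_S^{\otimes(k-t)}\big)=\langle F_t\phi,\chi_S\rangle,$$
so Lemma 5.2 applies with $B=1$. It gives
$$|\hat f(S)|\,(1-\|\Pi_kv\|^2)\le\epsilon/2.$$
Thus $\|\Pi_kv\|^2\ge1/2$, and some basis vector $\phi$ of $W_k$ has $|\phi\cdot v|^2\ge\tau^2/8\ge\eta^2$.

For uniform $(\mathbf j,\mathbf b)$ we have $\mathbb E[H_\phi^2]=1$ and
$$\phi\cdot v=\mathbb E\big[H_\phi(\mathbf j,\mathbf b)\,\chi_{T(\mathbf j)}(\mathbf b)\big],\qquad T(\mathbf j)=\{t:j_t\in S\}.$$
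By Claim 2.3, with probability at least $\eta^2/8$ over $\mathbf j$, the clipped function has a coefficient of magnitude at least $\eta^2/8$ at $T(\mathbf j)$. The probability that $\mathbf j$ misses some index is at most $ne^{-k/n}$, which is at most $\eta^2/16$ when $C$ is large. If no index is missed, then $\{j_t:t\in T(\mathbf j)\}=S$.

So each sequence yields the candidate $S$ with probability at least $\eta^2/16$, and all of them fail with probability at most $\epsilon^2/100$. By Parseval's identity there are at most $\epsilon^{-2}$ sets to find. Run the calls to Theorem 2.5 and the estimates of Step 4 with total failure probability $0.01$. A union bound finishes the proof. ∎

## 6 Refinement

Here we prove Theorem 4.1.

### 6.1 Local Frames

In this subsection $f$ may be complex-valued, with $|f|\le1$. Fix a noise rate $0<\delta\le1/4$, a center $w\in\mathbb D^n$, and a coloring $B_1,\dots,B_k$. Let $y$ be uniform and let $z\sim\mathrm{Ber}(\delta)^n$ be independent of it. For a complex number $u$, write $u^{[0]}=u$ and $u^{[1]}=\bar u$. Put
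$$\kappa=\sqrt{\delta(1-\delta)},\qquad\nu_j=\sqrt{1-\delta+\delta|w_j|^2}.$$

Define functions $p_j,q_j$ of $(y_j,z_j)$ by
$$p_j(0,0)=\frac1{\nu_j},\quad p_j(0,1)=\frac{w_j}{\nu_j},\quad q_j(0,0)=-\frac{\kappa\bar w_j}{(1-\delta)\nu_j},\quad q_j(0,1)=\frac{\kappa}{\delta\nu_j},$$
with the complex conjugate values when $y_j=1$. For each fixed $y_j$, they form an orthonormal basis of $L^2(\mathrm{Ber}(\delta))$.

Let $\Phi_s(y,z)\in\mathbb C^{[n]\times\{0,1\}}$ have entries
$$\Phi_s(j,b)=\mathbf 1\{j\in B_s,\ y_j=b\}\;q_j\prod_{l\in B_s\setminus\{j\}}p_l.$$
The *local probe* is
$$\Psi_t=f(y\oplus z)\Big(\prod_{j\in B_{t+1}\cup\cdots\cup B_k}p_j\Big)\,\Phi_1\otimes\cdots\otimes\Phi_t.$$
Fix $y$ and omit the factor $f$. Each entry is then either identically zero or a member of the product orthonormal basis in $z$, and no member occurs twice. So (3) holds. Claim 2.6(3) samples this probe.

On functions of one bit, the maps $G\mapsto\mathbb E_{z_j}[G(y_j\oplus z_j)p_j]$ and $G\mapsto\mathbb E_{z_j}[G(y_j\oplus z_j)q_j]$ have matrices
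$$P_j=\frac1{\nu_j}\begin{pmatrix}1-\delta&\delta w_j\\ \delta\bar w_j&1-\delta\end{pmatrix},\qquad Q_j=\frac\kappa{\nu_j}\begin{pmatrix}-\bar w_j&1\\1&-w_j\end{pmatrix}.\tag{4}$$
Since $1-\delta\le\nu_j^2\le1$, we have $\|P_j^{-1}\|\le2$ and $\|Q_j\|\le2\sqrt\delta\le1$.

**Lemma 6.1.** *Let $v=v_1\otimes\cdots\otimes v_k$, with $v_s$ supported on $B_s\times\{0,1\}$. Let $\gamma(y)=\prod_j\gamma_j(y_j)$, where each $\gamma_j$ takes values in $\mathbb T$. For $j\in B_s$, define*
$$R_j=\operatorname{diag}\big(v_s(j,0),v_s(j,1)\big)\,Q_jP_j^{-1},\qquad\mu_j=\langle R_j\gamma_j,\gamma_j\rangle.$$
*Let $\Lambda(\phi)=\langle F_k\phi,\gamma\rangle$, and suppose that*
$$\sum_s\|v_s\|^2+\sum_j|\mu_j|\le K,\qquad|\Lambda(v)|\ge\eta>0.$$
*If the sieve succeeds on the local probe with $\tau=\eta e^{-K}/(2k)$, then some basis vector $\phi$ of $W_k$ satisfies*
$$\min\big(|\Lambda(\phi)|,\,|\langle v,\phi\rangle|\big)\ge\eta\tau^2e^{-K}/8.$$

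*Proof.* Let $R^{(s)}=\sum_{j\in B_s}R_j$, where $R_j$ acts on coordinate $j$. Consider a class $B_s$ with $s>t$. In $F_t\phi$, the operator applied to $f$ on this class is $\bigotimes_{j\in B_s}P_j$. In $F_k(\phi\otimes v_{t+1}\otimes\cdots\otimes v_k)$, it is $R^{(s)}\bigotimes_{j\in B_s}P_j$. The two expressions apply the same operator on the first $t$ classes. Therefore
$$F_k(\phi\otimes v_{t+1}\otimes\cdots\otimes v_k)=R^{(t+1)}\cdots R^{(k)}F_t\phi.\tag{5}$$

Write $R_j^*\gamma_j=\bar\mu_j\gamma_j+\gamma_j^\perp$ with $\gamma_j^\perp\perp\gamma_j$. The norm bounds after (4) give
$$\|\gamma_j^\perp\|^2\le\|R_j^*\gamma_j\|^2\le2\big(|v_s(j,0)|^2+|v_s(j,1)|^2\big).$$
Let $\gamma^{(s)}=\prod_{j\in B_s}\gamma_j$. The functions $\gamma_j^\perp\prod_{l\in B_s\setminus\{j\}}\gamma_l$ are mutually orthogonal. Using $\sqrt2x\le1+x^2$, we get
$$\|(R^{(s)})^*\gamma^{(s)}\|\le\sum_{j\in B_s}|\mu_j|+\sqrt2\,\|v_s\|\le\exp\Big(\sum_{j\in B_s}|\mu_j|+\|v_s\|^2\Big).$$
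Also $\|v_s\|\le\exp(\|v_s\|^2)$. Take the inner product of (5) with $\gamma$, and move the operators onto $\gamma$. They act on disjoint classes, so these norms multiply. Hence Lemma 5.2 applies with $B=e^K$, and $|\Lambda(\Pi_kv)|\ge\eta/2$.

Now $\Lambda(\Pi_kv)=\sum_\phi\langle v,\phi\rangle\Lambda(\phi)$, summed over at most $4/\tau^2$ basis vectors. So some term has modulus at least $\eta\tau^2/8$. The lemma follows because $|\Lambda(\phi)|\le1$ and $|\langle v,\phi\rangle|\le\|v\|\le e^K$. ∎

### 6.2 Random Contractions

Lemma 6.1 gives a tensor whose correlation with $v$ is only $e^{-O(k)}$. This is still enough to capture a constant fraction of the factors of $v$.

**Lemma 6.2.** *For every $A\ge1$ there are $c\in(0,1)$ and a randomized polynomial-time algorithm with the following property. Its input is a unit tensor $\phi\in(\mathbb C^m)^{\otimes k}$, stored as a tensor train. It outputs subspaces $U_1,\dots,U_k\subseteq\mathbb C^m$, each of dimension at most $1/c$. If*
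$$|\langle v_1\otimes\cdots\otimes v_k,\phi\rangle|\ge A^{-k}\quad\text{and}\quad\sum_t\|v_t\|^2\le Ak,$$
*then $\sum_t\|\Pi_{U_t}v_t\|^2\ge ck$ with probability at least $c^k$.*

*Proof.* Set $T_0=\bar\phi$. In round $t$, let $M_t:\mathbb C^m\to(\mathbb C^m)^{\otimes(k-t)}$ contract its argument with the first index of $T_{t-1}$. Thus $\|M_t\|_F=\|T_{t-1}\|$. Put
$$\rho_t=M_t^*M_t/\|M_t\|_F^2,$$
or $\rho_t=0$ if $M_t=0$. Let $U_t$ be spanned by the eigenvectors of $\rho_t$ with eigenvalue at least $\theta=1/(32A^3)$, so that $\dim U_t\le1/\theta$. Then draw a standard complex Gaussian vector $\xi_t$ and set $T_t=M_t\xi_t$.

Each $T_t$ is a tensor train. We compute $M_t^*M_t$ by contracting the train with its conjugate, one index at a time from the far end. This takes polynomial time.

For the analysis, put
$$\pi_t=T_t\cdot(v_{t+1}\otimes\cdots\otimes v_k),\qquad d_t=v_t^*\rho_tv_t,\qquad D=4A^{3/2}.$$
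Write $\xi_t=\sigma v_t/\|v_t\|+\xi^\perp$ with $\xi^\perp\perp v_t$. Condition on the past and on a value of $\sigma$ with $D\le|\sigma|\le2D$.

The quantity $\pi_t$ equals $\sigma\pi_{t-1}/\|v_t\|$ plus a linear function of $\xi^\perp$. By the symmetry $\xi^\perp\mapsto-\xi^\perp$, with probability at least $1/2$,
$$|\pi_t|\ge D|\pi_{t-1}|/\|v_t\|.\tag{6}$$
By Markov's inequality, $\|M_t\xi^\perp\|^2\le4\|T_{t-1}\|^2$ with probability at least $3/4$. In that case,
$$\|T_t\|^2\le8\|T_{t-1}\|^2\,\frac{D^2d_t+\|v_t\|^2}{\|v_t\|^2}.\tag{7}$$
So, given the past, (6) and (7) both hold with probability at least $c'=\frac14\Pr[D\le|\sigma|\le2D]$.

Suppose they hold in every round. The scalar $T_k$ equals $\pi_k$, while $\|T_0\|=1$ and $|\pi_0|\ge A^{-k}$. Multiplying the inequalities gives
$$\prod_t8\big(d_t+\|v_t\|^2/D^2\big)\ge A^{-2k}.$$
By the AM–GM inequality,
$$\frac1k\sum_td_t\ge\frac1{8A^2}-\frac A{D^2}=\frac1{16A^2}.$$
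Finally, $d_t\le\|\Pi_{U_t}v_t\|^2+\theta\|v_t\|^2$, so $\sum_t\|\Pi_{U_t}v_t\|^2\ge k/(32A^2)$. Take $c=\min(c',\theta)$. ∎

### 6.3 Progress Measure

Our progress measure is $\|\omega-w\|^2$. In the procedure below, $A$ is an absolute constant fixed in the proof. If a step cannot be carried out, the procedure returns $w$.

> **Algorithm 4: Refine$(w,r)$**
>
> 1. With probability $1/2$, return $w$.
> 2. Set $\delta=L/r$. Choose a uniform integer $k\in[L/8,2L]$ and a random $k$-coloring.
> 3. Set $\eta=e^{-k}\epsilon/(8L)$ and $K=12L$. Run the sieve on the local probe with $\tau=\eta e^{-K}/(2k)$ and $\zeta=1/2$.
> 4. Apply Lemma 6.2 to a uniformly random basis vector of $W_k$, obtaining $U_1,\dots,U_k$.
> 5. Let $U\subseteq\mathbb C^n$ be spanned by the vectors $(\mathbf 1\{j\in B_t\}\,u(j,0))_j$ and $(\mathbf 1\{j\in B_t\}\,\overline{u(j,1)})_j$, over all $t$ and all $u\in U_t$.
> 6. Draw $u$ uniformly from the ball of radius $2\sqrt r$ in $U$. Return the point of $\mathbb D^n$ nearest to $w+u$.

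*Proof of Theorem 4.1.* The running time is polynomial because $k=O(L)$ and $1/\tau=e^{O(L)}$. Let $\Delta=\omega-w$. Step 1 handles the case $\|\Delta\|^2\le r/2$, so assume $r/2\le\|\Delta\|^2\le r$. Until $c_0$ is chosen at the end, we use only $\delta\le1/4$, and all constants are absolute.

*Expanding the wave.* We have
$$g_\omega(y\oplus z)=g_\omega(y)\prod_j\big(\omega_j^{[y_j]}\big)^{z_j}=g_\omega(y)\prod_j\big(\alpha_j^{[y_j]}p_j+\beta_j^{[y_j]}q_j\big),$$
where taking inner products with $p_j$ and $q_j$ gives
$$\alpha_j=\frac{1-\delta+\delta\omega_j\bar w_j}{\nu_j},\qquad\beta_j=\frac{\kappa\Delta_j}{\nu_j}.$$
Here $|\alpha_j|^2+|\beta_j|^2=1$ and $|\alpha_j|\ge1/2$. Let $\lambda=\sum_j|\beta_j|^2$. It lies between $\delta(1-\delta)\|\Delta\|^2$ and $\delta\|\Delta\|^2$, so $L/4\le\lambda\le L$.

Multiplying out, $\mathbb E[fg_\omega]=\sum_SI_S$, where
$$I_S=\mathbb E_{y,z}\Big[f(y\oplus z)\,g_\omega(y)\prod_{j\in S}\beta_j^{[y_j]}q_j\prod_{j\notin S}\alpha_j^{[y_j]}p_j\Big].$$
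Let $\mathbf S$ contain each $j$ independently with probability $|\beta_j|^2$. By Cauchy–Schwarz and orthonormality, every family $\mathcal F$ of sets satisfies
$$\Big|\sum_{S\in\mathcal F}I_S\Big|\le\Pr[\mathbf S\in\mathcal F]^{1/2}.\tag{8}$$
By Chernoff bounds, $|\mathbf S|\notin[\lambda/2,2\lambda]$ with probability at most $2e^{-\lambda/8}\le\epsilon^2/4$. So some integer $k\in[\lambda/2,2\lambda]\subseteq[L/8,2L]$ has
$$\Big|\sum_{|S|=k}I_S\Big|\ge\frac{\epsilon}{4L}=2e^k\eta.$$
By Claim 2.4, with probability $e^{-O(L)}$, Step 2 picks this $k$ and a coloring whose colorful sum has modulus at least $\eta$. Assume that it does.

*The colorful sum is a rank-one test.* Put $a_j=\beta_j/\alpha_j$, so that $\|a\|^2\le4\lambda\le8k$. Define
$$v_s(j,b)=\mathbf 1\{j\in B_s\}\,a_j^{[b]},\qquad\big(\gamma_j(0),\gamma_j(1)\big)=\frac{(\bar\alpha_j,\ \bar\omega_j\alpha_j)}{|\alpha_j|}.$$
In the notation of Lemma 6.1, the colorful sum equals $\Lambda(v)\prod_j|\alpha_j|$. Hence $|\Lambda(v)|\ge\eta$.

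From (4),
$$P_j\binom1{\bar\omega_j}=\binom{\bar\alpha_j}{\bar\omega_j\alpha_j},\qquad Q_j\binom1{\bar\omega_j}=\binom{\bar\beta_j}{\bar\omega_j\beta_j}.$$
It follows that $R_j\gamma_j=|a_j|^2\gamma_j$, so $\mu_j=|a_j|^2$. Therefore
$$\sum_s\|v_s\|^2+\sum_j|\mu_j|=3\|a\|^2\le12L=K.$$

By Lemmas 5.1 and 6.1, with probability $e^{-O(L)}$, Step 4 picks $\phi$ with $|\langle v,\phi\rangle|\ge e^{-O(L)}$. Since $k\ge L/8$, this is at least $A^{-k}$ for an absolute constant $A\ge16$. Also $\sum_s\|v_s\|^2=2\|a\|^2\le16k$. So Lemma 6.2 applies, and with further probability $c^k$,
$$Z:=\sum_t\|\Pi_{U_t}v_t\|^2\ge ck.$$

*Moving the center.* Restrict each $\Pi_{U_t}v_t$ to $B_t\times\{0,1\}$ and add the results. This gives $(u^0,u^1)\in\mathbb C^n\times\mathbb C^n$ with
$$u^0,\overline{u^1}\in U,\qquad\|u^0\|^2+\|u^1\|^2\le Z,\qquad\langle a,u^0\rangle+\langle\bar a,u^1\rangle=Z.$$
Thus $Z\le\sqrt{2Z}\,\|\Pi_Ua\|$, and so
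$$\|\Pi_Ua\|^2\ge ck/2\ge c\|a\|^2/16.$$
With $c_1=\sqrt c/8$, this reads $\|\Pi_Ua\|\ge2c_1\|a\|$.

Now set $c_0=c_1^2/2$. The hypothesis $r\ge L/c_0$ gives $\delta\le c_1/2$. Since $\kappa\Delta_j=(1-\delta+\delta\omega_j\bar w_j)a_j$, we have
$$\|\kappa\Delta-a\|\le2\delta\|a\|\le c_1\|a\|,\qquad\|\kappa\Delta\|\le\|a\|.$$
Hence $\|\Pi_U\Delta\|\ge c_1\|\Delta\|$.

The space $U$ has real dimension at most $4k/c$. By comparing volumes, Step 6 draws $u$ within $c_1\sqrt r/2$ of $\Pi_U\Delta$ with probability at least $(c_1/4)^{4k/c}$. In that case,
$$\|\Delta-u\|^2\le(1-c_1^2)r+c_1^2r/4\le(1-c_0)r.$$
Projecting onto the convex set $\mathbb D^n$, which contains $\omega$, cannot increase the distance. The probabilities above multiply to $e^{-O(L)}=\epsilon^{O(1)}$. ∎

# Appendix

## A Pruning

Set $\delta=L/r\le1/4$. For $w\in\mathbb T^n$, let $P_w=\bigotimes_jP_j$, with $P_j$ as in (4). Now $\nu_j=1$. The matrix $P_j$ has eigenvector $(1,\bar w_j)$ with eigenvalue $1$, and eigenvector $(1,-\bar w_j)$ with eigenvalue $1-2\delta$. For $w_j,w_j'\in\mathbb T$, the sine of the angle between the lines through $(1,\bar w_j)$ and $(1,\bar w_j')$ is $|w_j-w_j'|/2$.

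**Claim A.1.** *If $\|\omega-w\|^2\le r$, then $\|P_wf\|^2\ge e^{-4L}$.*

*Proof.* For $\delta\le1/4$ we have $(1-2\delta)^{-2}\le1+12\delta$. Hence
$$\|P_w^{-1}\bar g_\omega\|^2\le\prod_j\big(1+3\delta|\omega_j-w_j|^2\big)\le e^{3L}.$$
Since $P_w$ is Hermitian, $\epsilon\le|\langle f,\bar g_\omega\rangle|\le\|P_wf\|\,\|P_w^{-1}\bar g_\omega\|$. Finally, $\epsilon^2\ge e^{-L}$. ∎

**Claim A.2.** *For $w,w'\in\mathbb T^n$, we have $\|P_wP_{w'}\|\le\exp(-\delta\|w-w'\|^2/8)$.*

*Proof.* Both sides are multiplicative over coordinates, so consider one coordinate. Let $u$ be a unit vector and put $u'=P_{w'}u/\|P_{w'}u\|$. Let $s$ and $s'$ be the sines of the angles from $u'$ to the top eigenlines of $P_w$ and $P_{w'}$.

Applying $P_{w'}$ moves $u$ toward its top eigenline, and $1-(1-2\delta)^2\ge2\delta$. So
$$\|P_{w'}u\|^2\le1-2\delta s'^2,\qquad\|P_wu'\|^2\le1-2\delta s^2.$$
The sine of the angle is a metric on lines, so $s+s'\ge|w-w'|/2$. Therefore
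$$\|P_wP_{w'}u\|\le e^{-\delta(s^2+s'^2)}\le e^{-\delta|w-w'|^2/8}.\qquad∎$$

*Proof of Theorem 4.2.* The quantity $\|P_wf\|^2$ is the mean of
$$f(y\oplus z)\,f(y\oplus z')\prod_jp_j(y_j,z_j)\,\overline{p_j(y_j,z_j')},$$
which has modulus at most $1$. Using Claim 2.6(3), Prune estimates it to within $e^{-4L}/4$ for each $w\in\mathcal L$. It keeps the points with estimate at least $\frac34e^{-4L}$. From these it greedily selects a maximal subset $\mathcal L'$ with pairwise distances greater than $8\sqrt r$, and outputs at most $4e^{4L}$ of its points.

Suppose all estimates are accurate. By Claim A.1, the point near $\omega$ is kept. So $\mathcal L'$ has a point within distance $9\sqrt r$ of $\omega$.

It remains to show that $|\mathcal L'|\le4e^{4L}$. The operator $\sum_{w\in\mathcal L'}P_w^2$ has the same norm as the Hermitian block matrix $(P_wP_{w'})_{w,w'\in\mathcal L'}$. By Claim A.2, its off-diagonal blocks have norm at most $e^{-8L}$. Hence
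$$\tfrac12e^{-4L}|\mathcal L'|\le\sum_{w\in\mathcal L'}\|P_wf\|^2\le1+e^{-8L}|\mathcal L'|,$$
which gives the bound. ∎

## B Post-Processing

*Proof of Theorem 4.3.* We describe the procedure along with its analysis. If a step cannot be carried out, it returns $h=0$.

Let $r=1000L/c_0$ and $f'=fg_w$. Write $\chi_j=(-1)^{x_j}$. Then
$$g_\omega=g_w\prod_j(\alpha_j+\beta_j\chi_j),\qquad\alpha_j=\frac{1+\omega_j\bar w_j}2,\quad\beta_j=\frac{1-\omega_j\bar w_j}2.$$
Here $|\alpha_j|^2+|\beta_j|^2=1$ and $\sum_j|\beta_j|^2\le r/4$. So $\mathbb E[fg_\omega]=\sum_SI_S$, where
$$I_S=\mathbb E[f'\chi_S]\prod_{j\in S}\beta_j\prod_{j\notin S}\alpha_j,$$
and (8) holds for these numbers too. We have
$$\Pr[|\mathbf S|>r]\le2^{-r}\,\mathbb E\big[2^{|\mathbf S|}\big]\le2^{-r}e^{r/4}\le\epsilon^2/4.$$
Hence some integer $0\le k\le r$ has $|\sum_{|S|=k}I_S|\ge\epsilon/(2r+2)$. Guess $k$ uniformly.

We next construct a function $H(x,z)$ with
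$$\mathbb E|H|^2\le1,\qquad|\mathbb E[f(x)H(x,z)]|\ge e^{-O(L)},\tag{9}$$
where $x$ is uniform and $z\sim\mathrm{Ber}(1/4)^n$ is independent of it. If $k=0$, take $H=g_w(x)$.

If $k\ge1$, put $\eta=e^{-k}\epsilon/(4r+4)$ and choose a random $k$-coloring. By Claim 2.4, with probability at least $\eta$ the colorful sum has modulus at least $\eta$. Consider the local probe for the function $f'$, the center $(1,\dots,1)$ and $\delta=1/4$. By (4),
$$P_j1=1,\qquad P_j\chi_j=\chi_j/2,\qquad Q_j1=0,\qquad Q_j\chi_j=-2\kappa\chi_j.$$
Take $\gamma=1$, and for $j\in B_s$ set
$$u_j=\beta_j\prod_{l\in B_s\setminus\{j\}}\alpha_l,\qquad v_s(j,b)=-\frac{(-1)^bu_j}{2\kappa}.$$
The operator $\operatorname{diag}(v_s(j,0),v_s(j,1))\,Q_j$ sends $1$ to $0$ and $\chi_j$ to the constant $u_j$. Each $P_l$ preserves expectations. So $\Lambda(v)=\mathbb E_y[F_kv]$ is exactly the colorful sum, and every $\mu_j$ is $0$.

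Since $\sum_{j\in B_s}|u_j|^2\le1$ and $\kappa^2=3/16$, we have $\|v_s\|^2\le3$. Thus Lemma 6.1 applies with $K=3k$. Run the sieve with the threshold given there and $\zeta=1/2$, and pick a uniformly random basis vector $\phi$ of $W_k$. With probability $e^{-O(L)}$, it has $|\Lambda(\phi)|\ge e^{-O(L)}$. Define
$$H(x,z)=g_w(x)\;\phi\cdot(\Phi_1\otimes\cdots\otimes\Phi_k)(x\oplus z,\,z).$$
The substitution $y=x\oplus z$ shows that $\mathbb E[fH]=\Lambda(\phi)$ and $\mathbb E|H|^2\le1$. This is (9).

Finally, clip $H$ using the lower bound in (9), and fix a random $z$. Output one of the four functions $\pm\operatorname{Re}$, $\pm\operatorname{Im}$ of the result, chosen at random. By Claim 2.3, with probability $e^{-O(L)}$ its correlation with $f$ is at least $e^{-O(L)}$. It takes values in $[-1,1]$, and it can be evaluated from the tensor train for $\phi$ without access to $f$. ∎

## C Boosting

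The argument follows Kalai and Kanade [KK09]. It changes only the labels, so the same walk serves in every round.

*Proof of Theorem 3.4.* Let
$$m(t)=\min\big(1,\max(0,1-t)\big),\qquad\ell(t)=\int_t^\infty m(s)\,ds.$$
Then $\ell\ge0$, $\ell(0)=1/2$, and $\ell(t+s)\le\ell(t)-s\,m(t)+s^2/2$. Put $\eta=\epsilon/(B+1)$ and $\theta=\eta^{C_0}$. Start with $H=0$.

In each round, relabel the walk by $R=f\cdot m(fH)$, which takes values in $[-1,1]$. The candidates are $-\operatorname{sign}(H)$ and the outputs of $O(\log(1/\theta))$ independent runs of Wave Learner on $R$ with parameter $\eta$. Estimate $\mathbb E[Rh']$ to within $\theta/4$ for each candidate $h'$. If some estimate is at least $3\theta/4$, replace $H$ by $H+\theta h'/2$. Otherwise stop and output $h=\operatorname{sign}(H)$.

When the estimates are accurate, an update has $\mathbb E[Rh']\ge\theta/2$ and lowers $\mathbb E[\ell(fH)]$ by at least $\theta^2/8$. So there are at most $4/\theta^2$ updates, and we abort if there are more. With polynomially many samples, the following holds in all rounds with probability at least $0.9$: the estimates are accurate, and some run of Wave Learner meets its guarantee whenever its hypothesis holds.

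On this event, every candidate in the last round has correlation below $\theta$. Therefore
$$|\mathbb E[Rg_\omega]|<\eta\ \text{ for all }\omega\in\mathbb T^n,\qquad-\mathbb E[Rh]<\eta.$$
In particular, $|\mathbb E[R\Gamma]|\le\eta\|\Gamma\|_*$ for every function $\Gamma$.

Wherever $h\ne f$, we have $fH\le0$ and so $m(fH)=1$. Wherever $h=f$, we have $f(f^*-h)\le0$ and $m(fH)\le1$. Hence $f(f^*-h)\le R(f^*-h)$ pointwise, and
$$2\big(\Pr[h\ne f]-\Pr[f^*\ne f]\big)=\mathbb E[f(f^*-h)]\le\mathbb E[R(f^*-h)]\le\eta(B+1)=\epsilon.$$
This proves the first part. For the second, $f\Gamma\ge1$ gives
$$\Pr[h\ne f]\le\mathbb E[m(fH)\,f\Gamma]=\mathbb E[R\Gamma]\le\eta B\le\epsilon.\qquad∎$$

For thresholds of parities, the same proof works with the Fourier $\ell_1$ norm in place of $\|\cdot\|_*$. Take $\theta=\eta$, and use the candidates $\pm\chi_S$ returned by Find Parities.
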